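\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\Hil}{\mathscr{H}}
\newcommand{\Poly}{\mathscr{P}}
\newcommand{\Eig}{\mathscr{W}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\Ind}{\mathcal{I}}
\newcommand{\Lap}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cor}[1]{\langle #1\rangle}
\newcommand{\lcor}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
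\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Collapsed conformal field theories]{Collapsed conformal field theories and nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact space which arises as the collapsed limit of unitary two-dimensional conformal field theories has nonnegative Ricci curvature in the sense of Bakry and \'Emery, as predicted by Kontsevich and Soibelman. We only assume that the correlation functions of the light fields stay bounded, and we construct the space, its measure and its Laplacian. When the bounds are polynomial in the rescaled dimensions, the limit is a compact $\mathrm{RCD}(0,\infty)$ space. Moreover, when the normalized derivatives of the light fields also have bounded correlations, the dimension of the limit is at most the central charge.
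\end{abstract}
\maketitle

\section{Introduction}

The collapse of two-dimensional conformal field theories is an analogue of the collapse of Riemannian manifolds, proposed by Kontsevich and Soibelman in \cite{KS}. It occurs along a sequence of theories whose smallest nonzero scaling dimension $\eps$ tends to $0$. The fields whose dimensions are of order $\eps$ should then become functions on a compact space $X$, and their dimensions, divided by $\eps$, should become the eigenvalues of a Laplacian. Three predictions about this limit are made in \cite[Section 2.2]{KS}: the Laplacian is an operator of order two, the dimension of $X$ is at most the central charge, and the Ricci curvature of $X$ is nonnegative. The last one would link the moduli space of conformal field theories to Gromov's precompactness theorem. The purpose of this paper is to derive these predictions from the axioms of the theories.

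Roggenkamp and Wendland \cite{RW} made limits of conformal field theories precise, obtained commutative algebras from them, and computed the limit for toroidal models and for minimal models. Soibelman \cite{Soibelman}, drawing on unpublished ideas of Kontsevich, recast the prediction on curvature as a Bakry--\'Emery inequality, and argued on physical grounds that it should come from unitarity. Ooguri and Wang \cite{OW} argued that the normalized derivatives of light fields become free currents, whose number is limited by the central charge. We use both of these ideas. We know of no previous proof, for a general collapse, that the limit is a diffusion or that it obeys a curvature bound. The difficulty is that curvature is an effect of order $\eps^2$, while nothing is assumed about the states whose dimensions lie between $\eps$ and $1$. These states might carry part of the energy of a product away, and turn the limit into a jump process.

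Our construction resembles the scheme which Latr\'emoli\`ere introduced in \cite[Section 5]{Latremoliere} to study completeness for modules over quantum metric spaces. He takes the sequences of vectors which are bounded for a Sobolev-type norm, called a D-norm, passes to the closure, and divides by the null sequences. Leibniz inequalities allow the algebraic operations to survive in the quotient, and the limit module is then understood through its inner product, with values in the base algebra. As he does, we divide bounded sequences by null sequences, here in the state spaces of the theories, where an analogue of the D-norm is given by the rescaled Hamiltonian. The light fields do not form an algebra before the limit is taken, so the theorems of \cite{Latremoliere} do not apply. The role of the Leibniz inequality is played by a bound on the third moment of the operator product expansion, Lemma (\ref{moment-lemma}), which we obtain from reflection positivity. This bound is what controls the intermediate states.

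Our standing assumption is that the $n$-point functions of the normalized light fields are asymptotically bounded by the $n$-th power of a constant. This is automatic if these fields converge to eigenfunctions on a compact space, so our results on the Laplacian and on curvature apply to every such limit. We do not prove that every collapse is bounded in this sense. We also need the constant to grow polynomially to obtain a compact metric, and we need bounds on the derivatives of the fields to estimate the dimension, by which we mean the rank of the cotangent module.

We begin this paper with the axioms which we use and the definition of a collapse. We then construct the limit space and its Laplacian, and we prove in Theorem (\ref{local-thm}) that this Laplacian generates a diffusion. Our main result, Theorem (\ref{curvature-thm}), is the nonnegativity of the curvature, and Theorem (\ref{rcd-thm}) is its metric form. The last section bounds the dimension, in Theorem (\ref{dimension-thm}).

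\section{Conformal Field Theories and their Collapses}

We retain only the part of the structure of a compact unitary theory with a unique vacuum which involves its scalar fields of small dimension. All the properties below are standard \cite{Gawedzki,KS}.

\begin{notation}
Inner products are linear in their second variable. The open unit disc is $\Disc$, and $\Conf_n(U)$ is the set of $n$-tuples of distinct points of $U$. For a function of $z_1,\ldots,z_n$, we write $\partial_i,\bar\partial_i$ for the Wirtinger derivatives in $z_i$, $\nabla_i$ for the real gradient, and $\nabla_i^2=4\partial_i\bar\partial_i$.
\end{notation}

\begin{definition}\label{cft-def}
A \emph{theory} of central charge $c$ is given by:
\begin{enumerate}
\item a Hilbert space $\Hil=\bigoplus\Hil^{p,q}$, where $p,q\geq0$ and $p-q\in\mathbb{Z}$, with two commuting unitary representations $(L_n)$, $(\bar L_n)$ of the Virasoro algebra of central charge $c$, such that $L_0=p$ and $\bar L_0=q$ on $\Hil^{p,q}$, and such that $D=L_0+\bar L_0$ has compact resolvent and kernel $\C\Omega$; we call $p+q$ the \emph{energy} and $p-q$ the \emph{spin},
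\item an orthonormal basis $\phi_0=\Omega,\phi_1,\ldots$ of the subspace of energy less than $\frac12$, the Hermitian \emph{light fields}, with $D\phi_j=\Delta_j\phi_j$ and $\Delta_0<\Delta_1\leq\Delta_2\leq\cdots$,
\item smooth \emph{correlators} $\cor{\phi_{j_1}(z_1)\cdots\phi_{j_n}(z_n)}\in\C$ on $\Conf_n(\C)$, and smooth \emph{product vectors} $\ket{\phi_{j_1}(z_1)\cdots\phi_{j_n}(z_n)}\in\Hil$ on $\Conf_n(\Disc)$, with $\ket{\phi_j(0)}=\phi_j$,
\end{enumerate}
subject to the following axioms.
\begin{enumerate}
\item[(A1)] Correlators are invariant under permutations of their factors, any factor $\Omega(z)$ may be omitted, and for every M\"obius map $g$:
\[
\Big\langle\prod_i\phi_{j_i}(z_i)\Big\rangle=\prod_i|g'(z_i)|^{\Delta_{j_i}}\Big\langle\prod_i\phi_{j_i}(gz_i)\Big\rangle .
\]
\item[(A2)] The inner product of $\ket{\prod_r\phi_{l_r}(w_r)}$ with $\ket{\prod_i\phi_{j_i}(z_i)}$ is
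\[
\prod_r|w_r|^{-2\Delta_{l_r}}\Big\langle\prod_r\phi_{l_r}(1/\bar w_r)\prod_i\phi_{j_i}(z_i)\Big\rangle .
\]
\item[(A3)] For $m\geq-1$, the operator $L_m$ acts on $\ket{\prod_i\phi_{j_i}(z_i)}$ as
\[
\sum_i\Big(z_i^{m+1}\partial_i+\tfrac{m+1}{2}\Delta_{j_i}z_i^m\Big),
\]
and $\bar L_m$ acts by the conjugate differential operator.
\end{enumerate}
\end{definition}

One point of a correlator may be placed at infinity, by setting $\phi_j(\infty)=\lim_{z\to\infty}|z|^{2\Delta_j}\phi_j(z)$; this is the meaning of (A2) when $w_r=0$. Light fields have spin $0$, and they are annihilated by $L_n$ and $\bar L_n$ for $n>0$.

We recall three consequences of the axioms. First, by (A3), for $0<s\leq1$:
\begin{equation}\label{scale-eq}
s^D\ket{\textstyle\prod_i\phi_{j_i}(z_i)}=s^{\sum_i\Delta_{j_i}}\ket{\textstyle\prod_i\phi_{j_i}(sz_i)} .
\end{equation}
Second, for a light field $\phi$ of dimension $\Delta$, we have an orthogonal expansion
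\begin{equation}\label{descendant-eq}
\ket{\phi(z)}=\sum_{m,n\geq0}z^m\bar z^n\phi^{m,n},\qquad \|\phi^{m,n}\|^2=\frac{(\Delta)_m(\Delta)_n}{m!\,n!},
\end{equation}
where $\phi^{m,n}=L_{-1}^m\bar L_{-1}^n\phi/(m!\,n!)$ has energy $\Delta+m+n$, and $(\Delta)_m$ is the rising factorial. Thus, locally uniformly in $\Disc$, any derivative of $\ket{\phi(z)}$ is $O(\Delta^{1/2})$, and $\nabla^2\ket{\phi(z)}$ is $O(\Delta)$. Third, there are real numbers $C_{abl}$, symmetric in their indices, such that the light component of $\ket{\phi_a(z)\phi_b(w)}$ is
\begin{equation}\label{ope-eq}
\sum_lC_{abl}\,|z-w|^{\alpha_{abl}}\phi_l,\qquad \alpha_{abl}=\Delta_l-\Delta_a-\Delta_b .
\end{equation}

Unitarity will mostly be used in a crossed channel, as follows.

\begin{notation}
An \emph{insertion} $F$ is a finite real linear combination of symbols $Q\,\phi_{j_1}(z_1)\cdots\phi_{j_n}(z_n)$, where $Q$ is a real differential operator in the points. Its \emph{mirror image} $\bar F$ is obtained by replacing each $\phi_{j_i}(z_i)$ with $\phi_{j_i}(\bar z_i)$ before applying $Q$. Correlators and product vectors extend to insertions by linearity.
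\end{notation}

\begin{lemma}\label{positivity-lemma}
If $F$ and $G$ are insertions whose points lie in the upper half of $\Disc$, then $\big\langle\ket{F\bar F},s^D\ket{G\bar G}\big\rangle\geq0$ for all $s\in(0,1]$.
\end{lemma}

\begin{proof}
The maps $z\mapsto1/\bar z$ and $z\mapsto sz$ preserve the upper half-plane and commute with conjugation. By (A2) and Equation (\ref{scale-eq}), our inner product is thus $\cor{K\bar K}$ for an insertion $K$ in the upper half-plane. The Cayley map $g$ satisfies $g(\bar z)=1/\overline{g(z)}$ and $|g'(\bar z)|=|g'(z)|/|g(z)|^2$. Hence, by (A1) and (A2), $\cor{K\bar K}$ is the squared norm of the vector given by the image of $K$ under $g$.
\end{proof}

We now turn to sequences of theories.

\begin{definition}\label{collapse-def}
A \emph{collapse} is a sequence of theories, indexed by $k$, such that $\eps_k=\Delta_1^{(k)}$ tends to $0$. Let $W_k(\lambda)$ be the real span of the light fields of the $k$-th theory with $\Delta_j\leq\lambda\eps_k$. In the following, suprema are taken over $z\in K$ and over unit vectors $f_1,\ldots,f_n\in W_k(\lambda)$.
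\begin{enumerate}
\item The collapse is \emph{bounded} when, for all $\lambda\geq1$, there exists $M(\lambda)$ such that, for all $n$ and all compact $K\subseteq\Conf_n(\C)$:
\[
\limsup_{k\to\infty}\ \sup|\cor{f_1(z_1)\cdots f_n(z_n)}|\leq M(\lambda)^n .
\]
\item A bounded collapse is \emph{polynomial} when we can take $M(\lambda)=O(\lambda^{\kappa/2})$ for some $\kappa>0$.
\item A bounded collapse is \emph{regular} when, for all $\lambda$, all $m\leq n$ and all $K$:
\[
\sup|\nabla_1\cdots\nabla_m\cor{f_1(z_1)\cdots f_n(z_n)}|=O(\eps_k^{m/2}).
\]
\end{enumerate}
\end{definition}

Since $\|L_{-1}\phi_j\|^2=\Delta_j$, regularity simply asks that the \emph{normalized} derivatives of the light fields have bounded correlators too.

\begin{convention}\label{main-convention}
We fix a bounded collapse, and we omit the index $k$. By a diagonal argument, we pass to a subsequence along which:
\begin{enumerate}
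\item the central charges tend to their lower limit $c_\infty\in[0,\infty]$,
\item $\Delta_j/\eps$ tends to some $\lambda_j\in[0,\infty]$ for each $j$, where $\Delta_j=\infty$ if $\phi_j$ does not exist,
\item each correlator with indices in $\Ind=\{j:\lambda_j<\infty\}$ converges at one configuration.
\end{enumerate}
Note that $\lambda_0=0$ and $\lambda_1=1$. From now on, the fields in a correlator or a product vector have fixed indices in $\Ind$, while a sum over $l$ runs over all light fields. The symbols $O$ and $o$ refer to $k\to\infty$, and they are locally uniform in the points.
\end{convention}

\section{The Limit Space of a Collapse}

We first observe that light fields hardly depend on their positions, and are almost harmonic.

\begin{lemma}\label{gradient-lemma}
Let $G$ be a correlator, possibly with one point at infinity, and let $\Psi$ be a product vector. Then $G=O(1)$ and $\|\Psi\|=O(1)$, and for each finite point $z_i$:
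\[
\nabla_iG=O(\eps^{1/2}),\qquad\nabla_i^2G=O(\eps^{5/4}),\qquad\langle\Psi,D\Psi\rangle=O(\eps^{1/2}).
\]
\end{lemma}

\begin{proof}
A M\"obius change of coordinates multiplies $G$ by a factor $1+O(\eps)$. So $G$ is bounded even with a point at infinity, and $\Psi$ is bounded by (A2).

Translate and dilate the configuration so that $z_i$ is near $0$ and the other points are outside the closed unit disc. By (A2):
\begin{equation}\label{one-variable-eq}
G=\theta\,\big\langle\Psi',\ket{\phi_{j_i}(z_i)}\big\rangle,
\end{equation}
where the product vector $\Psi'$ and the factor $\theta=1+O(\eps)$ do not depend on $z_i$. Equation (\ref{descendant-eq}) gives $\nabla_iG=O(\eps^{1/2})$. By (A3) and (A2), $\langle\Psi,D\Psi\rangle$ is a combination of first derivatives of a correlator, up to $O(\eps)$, so it is $O(\eps^{1/2})$.

Last, $\nabla^2\ket{\phi_{j_i}(z_i)}$ is $O(\eps)$ and has energy at least $2$. The component of $\Psi'$ of energy at least $2$ is $O(\eps^{1/4})$, by the estimate just proven. Hence $\nabla_i^2G=O(\eps^{5/4})$.
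\end{proof}

\begin{lemma}\label{derivative-lemma}
Let $Y(z,w)$ be $\ket{\phi_a(z)\phi_b(w)}$ or one of its iterated Wirtinger derivatives, multiplied by a scalar which depends only on $k$. If $Y=O(1)$ on $\Conf_2(\Disc)$, then all the derivatives of $Y$ are $O(1)$.
\end{lemma}

\begin{proof}
By (A3), we have $L_{-1}Y=(\partial_z+\partial_w)Y$ and $L_0Y=(z\partial_z+w\partial_w+h)Y$ with $h=O(1)$, as well as the conjugate equations with some $\bar h=O(1)$. Solving for $\partial_z$ and $\partial_w$, we write each derivative of $Y$ as a polynomial in $L_0,\bar L_0,L_{-1},\bar L_{-1}$, with locally bounded coefficients, applied to $Y$. Now $Y(z,w)=\rho^{D-h-\bar h}Y(z/\rho,w/\rho)$ for $\rho<1$ close to $1$. Moreover $\|L_{-1}\xi\|\leq\|(1+L_0)\xi\|$ in any unitary representation of positive energy, and likewise for $\bar L_{-1}$. So our polynomial times $\rho^D$ is bounded, independently of $k$.
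\end{proof}

\begin{notation}
We fix a free ultrafilter. Let $\Hil_\infty$ be the Hilbert space of bounded sequences $(\xi_k)$, with $\xi_k$ in the $k$-th state space, divided by the sequences whose norms tend to $0$ along the ultrafilter. The image of a sequence is called its \emph{class}.

Let $\Poly$ be the algebra of real polynomials in indeterminates $e_j$, for $j\in\Ind\setminus\{0\}$, and let $e_0=1$. Let $\Eig$ be the real span of the $e_j$. We say that an insertion without derivatives \emph{represents} the polynomial obtained by replacing each $\phi_j(z)$ with $e_j$.
\end{notation}

\begin{theorem}\label{space-thm}
There exist a compact metrizable space $X$, a probability measure $\mu$ of full support on $X$, a realization of the $e_j$ as real continuous functions on $X$ which are orthonormal and separate points, and an isometric inclusion $L^2(X,\mu)\subseteq\Hil_\infty$, such that:
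\begin{enumerate}
\item $\cor{\phi_{j_1}(z_1)\cdots\phi_{j_n}(z_n)}$ converges locally uniformly to $\int e_{j_1}\cdots e_{j_n}\,d\mu$; in particular, $C_{abl}$ converges to $\int e_ae_be_l\,d\mu$ for $a,b,l\in\Ind$,
\item if $F$ represents $u\in\Poly$, then the class of $\ket{F}$ is the function $u$,
\item $\sum_{\lambda_j<\lambda}e_j(x)^2\leq M(\lambda)^2$ for all $x\in X$ and $\lambda\geq1$.
\end{enumerate}
In particular, only finitely many $\lambda_j$ lie below any given bound.
\end{theorem}

\begin{proof}
Since $\Conf_n(\C)$ is connected, Lemma (\ref{gradient-lemma}) shows that each correlator converges locally uniformly to a constant. By (A1), a point at infinity does not change this constant. These constants define a linear form $\mu$ on $\Poly$. If $F$ and $G$ represent $u$ and $v$, then by (A2) the classes of $\ket F$ and $\ket G$ have inner product $\mu(uv)$. Thus the class of $\ket F$ depends only on $u$, the form $\mu$ is real, and $\mu(u^2)\geq0$.

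Let $f$ be a real combination, of norm $1$, of the $e_j$ with $\lambda_j<\lambda$. Then $\mu(f^{2n})\leq M(\lambda)^{2n}$ for all $n$. For $u\in\Poly$, repeated use of the Cauchy--Schwarz inequality gives:
\[
\mu(f^2u^2)\leq\mu\big(f^{2^{n+1}}u^2\big)^{2^{-n}}\mu(u^2)^{1-2^{-n}}
\leq M(\lambda)^2\mu(u^4)^{2^{-n-1}}\mu(u^2)^{1-2^{-n}} .
\]
Letting $n\to\infty$, we see that multiplication by $f$ is a self-adjoint operator, of norm at most $M(\lambda)$, on the closed span in $\Hil_\infty$ of the classes of all product vectors. These operators commute and admit the class of $\Omega$ as a cyclic vector. They generate a separable unital C*-algebra $C(X)$, and the spectral theorem provides $\mu$ and Assertions (1) and (2).

The inequality $|f(x)|\leq M(\lambda)$, for all $f$ as above, is Assertion (3). Integrating it, we find that at most $M(\lambda)^2$ indices satisfy $\lambda_j<\lambda$.
\end{proof}

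Consider the D-norm $\|\xi\|+\eps^{-1/2}\|D^{1/2}\xi\|$. By Theorem (\ref{space-thm}), the classes of the sequences of bounded D-norm have the same closure as the span of the $e_j$. We have yet to show that $C(X)$ acts on this limit module. The next lemma is our substitute for a Leibniz inequality.

\begin{lemma}\label{moment-lemma}
For all $a,b\in\Ind$, we have $\displaystyle\sum_{l\,:\,\Delta_l\leq\eps^{1/8}}\Delta_l^3\,C_{abl}^2=O(\eps^3)$.
\end{lemma}

\begin{proof}
Let $f=\sum_jf_j\phi_j$ be one of $\phi_a$, $\phi_b$ and $\phi_a+\phi_b$. Let $F=\nabla^2f(z)$ and $G=\partial_yf(z)$, both evaluated at $z=x+\ii y=\ii/2$. Since $\nabla^2|z|^\alpha=\alpha^2|z|^{\alpha-2}$, Equation (\ref{ope-eq}) shows that the coefficients of $\phi_l$ in $\ket{F\bar F}$ and $\ket{G\bar G}$ are, respectively:
\begin{equation}\label{AB-eq}
\begin{split}
A_l&=\sum_{i,j}f_if_jC_{ijl}\,\alpha_{ijl}^2(\alpha_{ijl}-2)^2,\\
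B_l&=\sum_{i,j}f_if_jC_{ijl}\,\alpha_{ijl}(\alpha_{ijl}-1).
\end{split}
\end{equation}
Both vectors are $O(1)$ by Lemma (\ref{derivative-lemma}). Take $s=\eps^6$. On the states which are not light, $s^D$ has norm at most $\eps^3$. Hence Lemma (\ref{positivity-lemma}) gives:
\begin{equation}\label{rp-eq}
-\sum_ls^{\Delta_l}A_lB_l\leq O(\eps^3).
\end{equation}

Set $\beta_l=\sum_{i,j}f_if_jC_{ijl}$ and $\gamma_l^2=C_{aal}^2+C_{abl}^2+C_{bbl}^2$. We have $\sum_l\gamma_l^2=O(1)$ by Lemma (\ref{gradient-lemma}) and Equation (\ref{ope-eq}). As $\alpha_{ijl}=\Delta_l+O(\eps)$, we get, uniformly in $l$:
\[
-A_lB_l=\Delta_l^3(2-\Delta_l)^2(1-\Delta_l)\beta_l^2+O\big(\eps(\Delta_l+\eps)^2\gamma_l^2\big),
\]
and $(2-\Delta_l)^2(1-\Delta_l)\geq1$ since $\Delta_l<\frac12$. The sum of $\beta_l^2$ over our three choices of $f$ dominates a fixed multiple of $\gamma_l^2$. So Inequality (\ref{rp-eq}) yields a constant $C$ such that:
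\[
\sum_ls^{\Delta_l}\Delta_l^3\gamma_l^2\leq C\eps\sum_ls^{\Delta_l}(\Delta_l+\eps)^2\gamma_l^2+C\eps^3 .
\]
Now $C\eps(\Delta+\eps)^2\leq\frac12\Delta^3+C'\eps^3$ for all $\Delta\geq0$, and these sums are finite. Therefore the left-hand side is $O(\eps^3)$. Finally, $s^{\Delta}$ tends to $1$ uniformly for $\Delta\leq\eps^{1/8}$.
\end{proof}

We will use Lemma (\ref{moment-lemma}) through the following estimate, which is uniform in $R\geq1$:
\begin{equation}\label{tail-eq}
\sum_{l\,:\,R\eps<\Delta_l\leq\eps^{1/8}}(\Delta_l/\eps)^2\,C_{abl}^2=O(1/R).
\end{equation}
The indices $l$ with $\Delta_l\leq R\eps$ eventually lie in a fixed finite subset of $\Ind$, so we can pass to the limit term by term on them.

\begin{theorem}\label{basis-thm}
The family $(e_j)_{j\in\Ind}$ is an orthonormal basis of $L^2(X,\mu)$. Let $\Lap$ be the self-adjoint operator with $\Lap e_j=\lambda_je_j$, and let $P_t=e^{-t\Lap}$. Then $e_ae_b\in\dom\Lap$ for all $a,b\in\Ind$. Moreover, if $F$ represents $u\in\Poly$, then the class of $e^{-tD/\eps}\ket F$ is $P_tu$.
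\end{theorem}

\begin{proof}
The class of $\ket{\phi_a(\ii/2)\phi_b(-\ii/2)}$ is $e_ae_b$. Its component of energy greater than $\eps^{1/8}$ tends to $0$ by Lemma (\ref{gradient-lemma}), and the rest is $\sum_{\Delta_l\leq\eps^{1/8}}C_{abl}\phi_l$. By Estimate (\ref{tail-eq}), $e_ae_b$ lies in the closed span of the $e_l$, and in the domain of $\Lap$.

Since $e_a$ is bounded, this closed span is invariant under multiplication by $e_a$. It contains $1$, so it is $L^2(X,\mu)$. The last assertion holds for $u\in\Eig$, and it follows for all $u$ because $e^{-tD/\eps}$ and $P_t$ are contractions.
\end{proof}

\section{The Dirichlet Form of a Collapse}

Let $\En(f,g)=\langle\Lap^{1/2}f,\Lap^{1/2}g\rangle$ for real functions in $\dom\Lap^{1/2}$, and write $\En(f)=\En(f,f)$. We refer to \cite{FOT} for the theory of Dirichlet forms.

\begin{proposition}\label{markov-prop}
The form $\En$ is a regular Dirichlet form on $L^2(X,\mu)$, and $P_t1=1$.
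\end{proposition}

\begin{proof}
Represent $u,v\in\Poly$ by insertions $F,G$ in the upper half of $\Disc$. Then $F\bar F$ and $G\bar G$ represent $u^2$ and $v^2$. Lemma (\ref{positivity-lemma}) with $s=e^{-t/\eps}$, together with Theorem (\ref{basis-thm}), gives $\int u^2P_t(v^2)\,d\mu\geq0$. The squares of polynomials are dense in the positive cone of $C(X)$, so $P_t$ preserves positivity. As $P_t1=1$, the form $\En$ is a Dirichlet form.

The bounded functions in $\dom\En$ form an algebra, which therefore contains $\Poly$. Since $\Poly$ is dense in both $C(X)$ and $\dom\En$, the form is regular.
\end{proof}

The next identity is a familiar sum rule for eigenfunctions on a manifold, where it is obtained by integrating by parts; see for instance \cite{BH}. We prove it from crossing symmetry, and then use it in the opposite direction, to exclude jumps.

\begin{lemma}\label{sum-rule-lemma}
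For all $a\in\Ind$, we have $\En(e_a^2)=\frac43\lambda_a\int e_a^4\,d\mu$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_a$, $\Delta=\Delta_a$, and $G(z)=\cor{\phi(\infty)\phi(1)\phi(z)\phi(0)}$. By (A1):
\[
G(1-z)=G(z)\quad\text{and}\quad G(1/z)=|z|^{2\Delta}G(z).
\]
By (A1) and (A2), the inner product of $\ket{\phi(w)\phi(0)}$ with $\ket{\phi(z)\phi(0)}$ is $G(z\bar w)$. By (A3), the component of the latter vector in $\Hil^{p,q}$ is proportional to $z^{p-\Delta}\bar z^{q-\Delta}$. Hence the mean of $G$ on the circle $|z|=\rho<1$ has the form
\[
g(\rho)=\sum_Ew_E\,\rho^{E-2\Delta},\qquad w_E\geq0,
\]
where $E$ runs over the energies of the states of spin $0$. Moreover, $w_E=\sum_{\Delta_l=E}C_{aal}^2$ when $E<\frac12$.

Fix $\rho=\frac13$ and let $\Phi=\rho g'(\rho)$. We apply Green's formula on the region bounded by the circles $|z|=\rho$, $|z-1|=\rho$ and $|z|=1/\rho$. By the two symmetries of $G$, and by Lemma (\ref{gradient-lemma}):
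\[
-\rho^{2\Delta}\big(2\Delta g(\rho)+\Phi\big)-2\Phi=\frac1{2\pi}\iint\nabla^2G=O(\eps^{5/4}).
\]
Since $g(\rho)\to\int e_a^4\,d\mu$, we obtain $\Phi/\eps\to-\frac23\lambda_a\int e_a^4\,d\mu$.

On the other hand, $\Phi=\sum_Ew_E(E-2\Delta)\rho^{E-2\Delta}$. The sum $\sum_Ew_E(E-2\Delta)^2\rho^{E-2\Delta}$ is the mean of $\rho^2\nabla^2G$ on our circle, so it is $O(\eps^{5/4})$. Thus the terms with $E>\eps^{1/8}$ contribute $O(\eps^{9/8})$ to $\Phi$. Applying Estimate (\ref{tail-eq}) to the other terms, we get:
\[
\frac\Phi\eps\longrightarrow\sum_{l\in\Ind}(\lambda_l-2\lambda_a)\langle e_l,e_a^2\rangle^2=\En(e_a^2)-2\lambda_a\int e_a^4\,d\mu .
\]
Comparing the two limits concludes our proof.
\end{proof}

\begin{theorem}\label{local-thm}
The Dirichlet form $\En$ is strongly local, and every $\lambda_j$ is finite. Moreover, $\En$ admits a carr\'e du champ $\Gamma:\dom\En\times\dom\En\to L^1(X,\mu)$, with:
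\begin{equation}\label{gamma-eq}
\Gamma(e_a,e_b)=\tfrac12(\lambda_a+\lambda_b-\Lap)(e_ae_b)\in L^2(X,\mu).
\end{equation}
\end{theorem}

\begin{proof}
By the Beurling--Deny formula \cite[Section 3.2]{FOT}, for continuous $f,g\in\dom\En$:
\[
\En(f,g)=\En^{c}(f,g)+\int(f(x)-f(y))(g(x)-g(y))\,d\nu(x,y),
\]
where $\En^c$ is strongly local and $\nu$ is a positive measure off the diagonal. There is no killing term because $\En(1)=0$. The chain rule gives $4\En^c(f^3,f)=3\En^c(f^2,f^2)$. Since $4(s^3-t^3)(s-t)-3(s^2-t^2)^2=(s-t)^4$, we deduce:
\[
\int(e_a(x)-e_a(y))^4\,d\nu=4\En(e_a^3,e_a)-3\En(e_a^2)=4\lambda_a\int e_a^4\,d\mu-3\En(e_a^2).
\]
This is zero by Lemma (\ref{sum-rule-lemma}). The $e_a$ separate points, so $\nu=0$.

If $\Ind$ were finite, then $X$ would be finite. A strongly local form on a finite set vanishes, whereas $\lambda_1=1$. So every $\lambda_j$ is finite.

By Theorem (\ref{basis-thm}), the mutual energy measure of $e_a$ and $e_b$ has the density given in Equation (\ref{gamma-eq}). Energy measures depend continuously on their arguments, for the total variation norm, and $\Eig$ is dense in $\dom\En$. Thus they are all absolutely continuous.
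\end{proof}

\section{Curvature}

We write $\Gamma(f)=\Gamma(f,f)$. On a closed Riemannian manifold with the measure $e^{-V}d\mathrm{vol}$, the inequality of the next theorem is equivalent to $\mathrm{Ric}+\operatorname{Hess}V\geq0$ \cite{BE,BGL}. In general, it is the Bakry--\'Emery condition $\mathrm{BE}(0,\infty)$.

\begin{theorem}\label{curvature-thm}
The limit of any bounded collapse has nonnegative curvature:
\[
\forall f\in\dom\En\quad\forall t\geq0\qquad\Gamma(P_tf)\leq P_t\Gamma(f).
\]
\end{theorem}

\begin{proof}
Let $g=\sum_jg_je_j\in\Eig$, $u\in\Poly$ and $r>0$. Let $F$ represent $u$ in the upper half of $\Disc$, and let $G=\sum_jg_j\nabla^2\phi_j(\ii/2)$. By Lemma (\ref{positivity-lemma}):
\[
\eps^{-2}\big\langle\ket{F\bar F},e^{-rD/\eps}\ket{G\bar G}\big\rangle\geq0 .
\]
Both vectors are $O(1)$, so the states which are not light contribute $O(\eps^{-2}e^{-r/2\eps})$, which tends to $0$. The coefficient of $\phi_l$ in $\ket{G\bar G}$ is the number $A_l$ of Equation (\ref{AB-eq}), with $g$ in place of $f$. By the Cauchy--Schwarz inequality, the light states with $\Delta_l>R\eps$ contribute at most a constant times $\sup_{x>R}(1+x)^2e^{-rx}$. We may thus pass to the limit term by term, and we obtain:
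\[
4\int u^2\sum_{i,j}g_ig_j(\Lap-\lambda_i-\lambda_j)^2P_r(e_ie_j)\,d\mu\geq0 .
\]
As $u$ is arbitrary, it follows that, almost everywhere:
\begin{equation}\label{bochner-eq}
\sum_{i,j}g_ig_j(\Lap-\lambda_i-\lambda_j)^2P_r(e_ie_j)\geq0 .
\end{equation}

Now let $f\in\Eig$ and $t>0$, and set $\Lambda(r)=P_r\big((P_{t-r}f)^2\big)$. By The\-o\-rem (\ref{basis-thm}), this $L^2$-valued function is $C^1$ on $[0,t]$ and smooth on $(0,t]$. Its second derivative is the left-hand side of Inequality (\ref{bochner-eq}), for $g=P_{t-r}f$. By Equation (\ref{gamma-eq}), $\Lambda'(r)=2P_r\Gamma(P_{t-r}f)$. The inequality $\Lambda'(0)\leq\Lambda'(t)$ is thus our claim for $f$. It extends to $\dom\En$, since $\Eig$ is dense and $\Gamma$ is continuous with values in $L^1$.
\end{proof}

In particular, we obtain the prediction of \cite{KS} in its original setting.

\begin{corollary}\label{smooth-cor}
Let $X$ be a closed Riemannian manifold with a smooth probability measure $\mu=e^{-V}d\mathrm{vol}$, and let $(e_j)$ be a real orthonormal eigenbasis of its weighted Laplacian, with increasing eigenvalues $(\lambda_j)$. Assume that, along some collapse, $\Delta_j/\eps\to\lambda_j$ for all $j$, and that all correlators $\cor{\phi_{j_1}(z_1)\cdots\phi_{j_n}(z_n)}$ converge locally uniformly to $\int e_{j_1}\cdots e_{j_n}\,d\mu$. Then $\mathrm{Ric}+\operatorname{Hess}V\geq0$. If $\mu$ is proportional to the volume, then $\mathrm{Ric}\geq0$.
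\end{corollary}

\begin{proof}
The collapse is bounded, with $M(\lambda)^2=\sup_x\sum_{\lambda_j\leq\lambda}e_j(x)^2$. Its limit has the same eigenvalues and the same moments as $X$, so it is isomorphic to $X$ as a Dirichlet space. We apply Theorem (\ref{curvature-thm}).
\end{proof}

We now produce a metric. In the manner of Connes' distance, we set:
\[
\mathsf{d}(x,y)=\sup\{|f(x)-f(y)|:f\in\dom\En\cap C(X),\ \Gamma(f)\leq1\}.
\]
We use the main theorem of Ambrosio, Gigli and Savar\'e \cite{AGS} in the following form. Let $\En$ be a strongly local Dirichlet form with a carr\'e du champ and with $P_t1=1$, over a probability measure of full support on a compact metrizable space. Assume that every $f$ with $\Gamma(f)\leq1$ has a continuous representative, that $\mathsf d$ is a metric which induces the topology, and that $\mathrm{BE}(0,\infty)$ holds. Then $(X,\mathsf d,\mu)$ is an $\mathrm{RCD}(0,\infty)$ space, and $\En$ is twice its Cheeger energy.

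\begin{theorem}\label{rcd-thm}
If the collapse is polynomial, then $\mathsf d$ metrizes $X$, and $(X,\mathsf d,\mu)$ is a compact $\mathrm{RCD}(0,\infty)$ space whose Laplacian is $-\Lap$.
\end{theorem}

\begin{proof}
By Assertion (3) of Theorem (\ref{space-thm}), we have $\sum_je^{-2t\lambda_j}e_j(x)^2\leq Ct^{-\kappa}$ for $0<t\leq1$. Hence $P_t$ maps $L^2$ into $C(X)$, and $\|P_t\psi\|_2^2\leq Ct^{-\kappa}\|\psi\|_1^2$ by duality. Therefore, for $\psi\in\dom\En$:
\begin{equation}\label{nash-eq}
\|\psi\|_2^2\leq2t\,\En(\psi)+Ct^{-\kappa}\|\psi\|_1^2 .
\end{equation}

We run De Giorgi's iteration. Let $\Gamma(g)\leq1$ and $0<\delta\leq1$. Set $h_n=2\delta(1-2^{-n})$, $\delta_n=2^{-n}\delta$, $m_n=\mu(g>h_n)$ and $\vartheta=4^{-\kappa}$. The function $\psi=\min\{(g-h_n)_+,\delta_n\}$ satisfies $\En(\psi)\leq m_n$ by strong locality, as well as $\|\psi\|_1\leq\delta_nm_n$ and $\|\psi\|_2^2\geq\delta_n^2m_{n+1}$. Inequality (\ref{nash-eq}) with $t=\vartheta\delta_n^2/4$ gives:
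\[
m_{n+1}\leq\tfrac\vartheta2m_n+C'\delta^{-2\kappa}\vartheta^{-n}m_n^2 .
\]
If $C'\delta^{-2\kappa}m_0\leq\vartheta/2$, then $m_n\leq\vartheta^nm_0$ by induction, and thus $g\leq2\delta$ almost everywhere. Applying this to $g=(|f_n|-\delta)/2$, we conclude that if $\Gamma(f_n)\leq4$ and $\|f_n\|_2\to0$, then $\|f_n\|_\infty\to0$.

If $\Gamma(f)\leq1$, then $\Gamma(P_tf)\leq1$ by Theorem (\ref{curvature-thm}). So $P_tf\to f$ in $L^\infty$ as $t\to0$, and $f$ has a continuous representative. The set $\{f:\Gamma(f)\leq1,\int f\,d\mu=0\}$ is totally bounded in $L^2$, since $\lambda_1=1$ and $\lambda_j\to\infty$. By the previous paragraph, it is totally bounded in $C(X)$, so $\mathsf d$ is finite and continuous. Last, $\Gamma(e_j)\leq e^{2\lambda_j}P_1\Gamma(e_j)$ is bounded, so $\mathsf d$ separates points. A continuous metric on a compact space induces its topology, and \cite{AGS} applies.
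\end{proof}

\section{Dimension}

The carr\'e du champ is the inner product, with values in functions on $X$, of the module of differential forms. We now identify these forms with limits of currents, and we bound the rank of their module. We assume in this section that our collapse is regular.

\begin{notation}
We write $\Gamma_{ab}=\Gamma(e_a,e_b)$ and $z_{ij}=z_i-z_j$. The \emph{currents} are $J_a=\ii\eps^{-1/2}\partial\phi_a$ and $J'_a=\ii\eps^{-1/2}\bar\partial\phi_a$.
\end{notation}

By (A1), $J_a(z)\,dz$ transforms as a one-form under M\"obius maps, up to a term $O(\eps^{1/2})\phi_a(z)$, and so does $J'_a(z)\,d\bar z$. Regularity therefore implies that all correlators and product vectors containing currents are $O(1)$, even with a point at infinity or at the origin. So Equation (\ref{one-variable-eq}) holds for these correlators as well, with $\Psi'=O(1)$. Together with Equation (\ref{descendant-eq}), it shows that:
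\begin{enumerate}
\item all their derivatives with respect to a single point are $O(1)$,
\item their gradient in the position of a field $\phi_j$ is $O(\eps^{1/2})$,
\item their derivative $\bar\partial$ in the position of a current $J_a$ is $O(\eps^{1/2})$, and so is their derivative $\partial$ in the position of a current $J'_a$.
\end{enumerate}
Thus they converge locally uniformly along our ultrafilter. The limits are holomorphic in the positions of the $J_a$, antiholomorphic in those of the $J'_a$, and independent of the other positions. By (A2), the same holds for the classes of product vectors. We denote by $\lcor{J_{a_1}(z_1)\cdots J_{a_n}(z_n)\,u}$ the limit correlator of these currents and of an insertion which represents $u\in\Poly$. It is a one-form on the Riemann sphere in each variable.

\begin{lemma}\label{pole-lemma}
The class of $Y(z)=\ket{J_a(z)J_b(0)}$ is a holomorphic function on $\Disc\setminus\{0\}$, whose principal part at $0$ is $\Gamma_{ab}/z^2$.
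\end{lemma}

\begin{proof}
By (A3), the component of $Y(z)$ of spin $\ell$ is its Fourier component of frequency $\ell-2$ in $\arg z$. By equicontinuity (Lemma (\ref{derivative-lemma})), its class is the term in $z^{\ell-2}$ of the Laurent series. Also by (A3), $\bar L_0Y=(\bar z\bar\partial+O(\eps))Y$, so $\langle Y,\bar L_0Y\rangle=O(\eps^{1/2})$. We may therefore discard the components in $\Hil^{p,q}$ with $2q>\eps^{1/8}$. As $p\geq0$, no component of negative spin remains.

By Equation (\ref{ope-eq}), the remaining component of spin $0$ is:
\[
\frac1{z^2}\sum_{\Delta_l\leq\eps^{1/8}}\frac{\alpha_{abl}}{2\eps}\Big(\frac{\alpha_{abl}}2-1\Big)|z|^{\alpha_{abl}}C_{abl}\,\phi_l .
\]
Its class is $\Gamma_{ab}/z^2$, by Estimate (\ref{tail-eq}) and Equation (\ref{gamma-eq}).

Let $\Pi$ be the projection on the sum of the spaces $\Hil^{q+1,q}$ with $2q\leq\eps^{1/8}$. We are left to show that $\Pi Y(z)\to0$. Let $Z(z,w)=\ket{J'_a(z)J_b(w)}$. By (A3), the component of $\ket{\phi_a(z)J_b(0)}$ in $\Hil^{q+1,q}$ is proportional to $|z|^{2q-\Delta_a-\Delta_b}$. As this function is radial, $\|\Pi Y(z)\|=\|\Pi Z(z,0)\|$. Moreover, $\bar\partial_z$ multiplies the corresponding component of $Z(z,0)$ by $(-1+o(1))/\bar z$. Now $\Pi\bar L_{-1}=0$ since $q<1$, so $\Pi\bar\partial_zZ=-\Pi\bar\partial_wZ$ by (A3). Hence:
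\[
\|\Pi Y(z)\|=O\big(\|\bar\partial_wZ(z,0)\|\big).
\]
The second derivatives of $Z$ are $O(1)$ by Lemma (\ref{derivative-lemma}), so the class of $\bar\partial_wZ$ is the derivative of the class of $Z$. The latter is holomorphic in $w$, which concludes our proof.
\end{proof}

\begin{lemma}\label{wick-lemma}
For all $u\in\Poly$, we have $\lcor{J_a(z_1)J_b(z_2)\,u}=z_{12}^{-2}\int\Gamma_{ab}\,u\,d\mu$, and
\[
\Big\langle\!\!\Big\langle\prod_{i=1}^4J_{a_i}(z_i)\,u\Big\rangle\!\!\Big\rangle=\sum_{\{\{i,j\},\{r,s\}\}}\frac1{z_{ij}^2z_{rs}^2}\int\Gamma_{a_ia_j}\Gamma_{a_ra_s}\,u\,d\mu,
\]
where the sum runs over the three pairings of $\{1,2,3,4\}$.
\end{lemma}

\begin{proof}
In the variable $z_1$, each limit correlator is a one-form on the sphere, holomorphic away from the other currents. To study it near $z_2$, we translate and dilate so that $z_2=0$ and all the other points are outside the closed unit disc. By (A2), it is then the inner product of a vector $\Psi'\in\Hil_\infty$ with the class of $Y(z_1)$. By Lemma (\ref{pole-lemma}), its principal part is $\langle\Psi',\Gamma_{a_1a_2}\rangle/z_{12}^2$.

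For $v\in\Poly$, the number $\langle\Psi',v\rangle$ is the limit correlator of $uv$ and of the remaining currents. If no current remains, it is $\int uv\,d\mu$. If two remain, it is $z_{34}^{-2}\int\Gamma_{a_3a_4}uv\,d\mu$, by the first formula. These expressions are continuous in $v\in L^2$, so they hold for $v=\Gamma_{a_1a_2}$. A meromorphic one-form on the sphere is determined by its principal parts. This proves the first formula, and then the second.
\end{proof}

We can now compare the stress tensor with quadratic expressions in the currents, as in Sugawara's construction.

\begin{theorem}\label{dimension-thm}
If the collapse is regular, then for all $f_1,\ldots,f_n\in\dom\En$, the matrix $(\Gamma(f_i,f_j))_{i,j}$ has rank at most $c_\infty$ almost everywhere.
\end{theorem}

\begin{proof}
We may assume that $c_\infty<\infty$. Fix $n$ indices, and let $\boldsymbol\Gamma=(\Gamma_{ab})$ be the corresponding $n\times n$ matrix. Let $S=(S_{ab})$ be a symmetric matrix with entries in $\Poly$, represented by insertions $F_{ab}$ in $\Disc$, away from $0$. For distinct $z_1,z_2$ near $0$, let $\Xi\in\Hil_\infty$ be the class of $\sum_{a,b}\ket{J_a(z_1)J_b(z_2)F_{ab}}$.

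The reflection in (A2) sends $J_a(z)$ to $\bar z^{-2}J_a(1/\bar z)$, up to a term which tends to $0$. By Lemma (\ref{wick-lemma}), the orthogonal projection of $\Xi$ on $L^2(X,\mu)$ is $\tr(S\boldsymbol\Gamma)/z_{12}^2$. Its squared norm is the contribution to $\|\Xi\|^2$ of one of the three pairings. The other two pairings give the squared norm of the orthogonal part $\Xi^\perp$:
\[
\|\Xi^\perp\|^2=\left(\frac1{(1-|z_1|^2)^2(1-|z_2|^2)^2}+\frac1{|1-\bar z_1z_2|^4}\right)\int\tr(S\boldsymbol\Gamma S\boldsymbol\Gamma)\,d\mu .
\]

Let $v=\sum_jv_je_j\in\Eig$, and let $T$ be the class of $L_{-2}\sum_jv_j\phi_j$. It has energy at least $2$, so it is orthogonal to $L^2(X,\mu)$. The Virasoro relations give $\|T\|^2=\frac{c_\infty}2\|v\|_2^2$. To compute $\langle T,\Xi\rangle$, we differentiate (A3), for $m=2$, in $z_1$ and $z_2$. The terms which contain a dimension $\Delta_j$, or a derivative in a point of $F_{ab}$, are $O(\eps^{1/2})$ after normalization. What remains is:
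\[
\langle T,\Xi\rangle=\sum_{i=1}^2\big(z_i^3\partial_i+3z_i^2\big)\frac1{z_{12}^2}\int v\tr(S\boldsymbol\Gamma)\,d\mu=\int v\tr(S\boldsymbol\Gamma)\,d\mu .
\]
We apply the Cauchy--Schwarz inequality to $T$ and $\Xi^\perp$, and let $z_1,z_2\to0$:
\begin{equation}\label{sugawara-eq}
\left(\int v\tr(S\boldsymbol\Gamma)\,d\mu\right)^2\leq c_\infty\int v^2\,d\mu\int\tr(S\boldsymbol\Gamma S\boldsymbol\Gamma)\,d\mu .
\end{equation}
Since the entries of $\boldsymbol\Gamma$ are in $L^2$, this inequality extends to all real $v\in L^2$ and all bounded measurable real symmetric $S$.

Assume that $\boldsymbol\Gamma$ is invertible on a set of positive measure. Then $\boldsymbol\Gamma^{-1}$ is bounded on some set $B$ with $\mu(B)>0$. Taking $v=1_B$ and $S=1_B\boldsymbol\Gamma^{-1}$ in Inequality (\ref{sugawara-eq}), we get $n^2\mu(B)^2\leq c_\infty\,n\,\mu(B)^2$, that is, $n\leq c_\infty$.

Thus all principal minors of $(\Gamma_{ab})$ of size greater than $c_\infty$ vanish almost everywhere. These matrices are positive semidefinite, so our theorem holds for $f_1,\ldots,f_n\in\Eig$. The general case follows by approximation in $\dom\En$, after passing to a subsequence along which the matrices converge almost everywhere.
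\end{proof}

In the setting of Corollary (\ref{smooth-cor}), a regular collapse therefore satisfies $\dim X\leq c_\infty$. We conclude this section by checking that our bounds are attained.

\begin{example}
Consider the toroidal theory of a flat $d$-torus dilated by the factor $k$, whose central charge is $d$. For large $k$, its light fields are the real combinations of vertex operators $V_p$, of dimension $|p|^2$, where $p$ lies in a fixed lattice divided by $k$. The correlator $\cor{\prod_iV_{p_i}(z_i)}$ equals $\prod_{i<j}|z_{ij}|^{2p_i\cdot p_j}$ if $\sum_ip_i=0$, and it vanishes otherwise.

Counting lattice points shows that this collapse is polynomial, with $\kappa=d/2$. Each term of a derivative in $m$ distinct points contains at least $m/2$ factors $p_i\cdot p_j=O(\eps)$, so the collapse is regular. Its limit is the flat torus. Hence neither the curvature bound $0$ nor the dimension bound $c_\infty$ can be improved.
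\end{example}

\begin{remark}
One should not expect $\mu$ to be a Riemannian volume in general, nor the condition $\mathrm{RCD}(0,\infty)$ to improve to $\mathrm{RCD}(0,c_\infty)$. The limit found in \cite{RW} for the unitary minimal models, whose central charges tend to $1$, is an interval with a measure proportional to $\sin^2x\,dx$.
\end{remark}

\end{document}
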